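\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Zero-cycles and fibrations]{The fibration method for zero-cycles extends to rationally connected bases}
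\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harpaz and Wittenberg (2016), completing a line of work begun by Salberger (1988), proved that the local-global conjecture (E) for zero-cycles passes from the fibres to the total space of a rationally connected fibration over projective space. We treat any rationally connected base $Y$ satisfying (E), with no restriction on the degenerate fibres. The defect of (E) on the total space is bounded by a finite Galois cohomology group attached to $Y$ alone. This group vanishes for Fano complete intersections of dimension at least three, and for every $Y$ after a finite extension of the ground field. For general $Y$ the bound uses a recent theorem of Tian and Xu over finite fields.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a number field and $X$ a smooth, projective, geometrically integral $k$-variety which is (geometrically) rationally connected. Consider the families $(z_v)\in\prod_v\CH_0(X_{k_v})$ whose members all have the same degree and which are orthogonal to $\Br X$ for the Brauer--Manin pairing. Let $E(X)$ be the quotient of this group by the image of $\CH_0(X)$. One says that $X$ \emph{satisfies} (E) if $E(X)=0$. For rationally connected varieties, this is the conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito (\cite{CTS}, \cite{KS}; see \cite[Rappel 1.3]{HW2}).

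Let $f:X\to Y$ be a dominant morphism between two such varieties, with rationally connected geometric generic fibre. We say that \emph{the fibres satisfy} (E) if there is a dense open set $U\subset Y$ such that $X_u$ satisfies (E) for every number field $K\supset k$ and every $u\in U(K)$. The fibration problem is to deduce (E) for $X$ from (E) for $Y$ and for the fibres. We prove (Theorems \ref{main} and \ref{variant}):

\medskip
\emph{If $Y$ and the fibres of $f$ satisfy {\rm(E)}, then the order of $E(X)$ divides that of the finite group $\Sha^1_\omega(k,H^2(\overline Y,\Q/\Z(1)))$. In particular, if this group vanishes, then $X$ satisfies {\rm(E)}.}
\medskip

Here $\Sha_\omega$ denotes the classes which vanish at almost all places. If $\Br\overline Y=0$, the group is $\Sha^2_\omega(k,\Pic\overline Y)$. It is zero for every smooth Fano complete intersection of dimension at least $3$. For an arbitrary $Y$, it is zero as soon as $k$ contains a certain number field. We do not know whether it can be removed from the statement in general.

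In this generality we use a recent preprint of Tian and Xu \cite{TX}, which enters only in \S5. It is not needed when $Y$ is a surface, nor for the following application (Corollary \ref{birch}): \emph{every fibration into homogeneous spaces of connected linear groups over a smooth hypersurface of degree $\delta\ge3$ in $\P^N_k$, with $N\ge(\delta-1)2^\delta$, satisfies {\rm(E)}.}

The first fibration theorem for zero-cycles is due to Salberger \cite{Sal}, for conic bundles over $\P^1$. His device is to look for a closed point of large degree on the base, that is, for a rational point on a large symmetric power of it, where enough parameters are available to do without Schinzel's hypothesis. It was developed in \cite{CTSD}, \cite{CTSkSD} and \cite{W}, among other papers. Harpaz and Wittenberg \cite{HW} solved the problem for all rationally connected fibres when the base is birational to $\P^n$, to a curve, or to the product of the two. For other bases, Liang \cite{Li2} obtained results over Ch\^atelet surfaces and certain homogeneous spaces. He assumes either that all fibres are split or that the generic fibre has a zero-cycle of degree one.

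Two difficulties appear over a general base. First, one cannot simply apply \cite{HW} above a curve drawn on $Y$. The conjecture for that curve depends on a Tate--Shafarevich group, and the Brauer group of the curve imposes conditions which are not visible on $Y$. Second, the kernel of $H^3(Y,\mathbb G_m)\to H^3(X,\mathbb G_m)$ can produce reciprocity laws above curves which do not come from $\Br X$.

The new point in this paper is to keep the local rational equivalences supplied by (E) for $Y$ as part of the data. They define a character $\theta$ of a finite relative cohomology group (Definition \ref{lifting}). Over the locus where $f$ is smooth, we show that these equivalences can all be carried, modulo $n$, by one global curve, without changing $\theta$ (Proposition \ref{onecurve}). On that curve only one linear system is involved, so Salberger's device applies and the Tate--Shafarevich group plays no part. This gives a lifting theorem valid over \emph{any} smooth base (Theorem \ref{open}). In \S4 we deal with the degenerate fibres, and we alter the local equivalences so as to make $\theta$ vanish.

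\bigskip
\noindent{\bf Reminders and notation}
\medskip

Fields have characteristic zero and varieties are quasi-projective. We write $T_v=T\times_kk_v$. A local field is a finite extension of some $k_v$. \'Etale cohomology has coefficients $\Q/\Z(1)$ unless others are shown. For a local field or a number field $F$, one has $H^2(F)=\Br F$ and $H^3(F)=0$.

For a smooth $F$-variety $T$, we write $H_i(T)$ for Suslin homology (\cite{SV}, \cite{V}). The group $H_0(T)$ is generated by the closed points of any dense open set. If $T$ is projective of dimension $d$, then $H_i(T)=\CH^d(T,i)$. If $T$ is an affine curve with completion $T^c$ and boundary $\partial$, then $H_0(T)=\Pic(T^c,\partial)$ and $H_1(T)=0$.

For any morphism $T'\to T$ of smooth varieties, mapping cones define relative groups $H_i(T,T')$ and $H^i(T,T')$. An element of $H_1(T,T')$ is represented by a finite correspondence $\Gamma$ from $\A^1$ to $T$, together with a zero-cycle on $T'$ with image $\Gamma(0)-\Gamma(1)$. Finite correspondences act on \'etale cohomology, which gives a pairing
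$$H^3(T,T')\times H_1(T,T')\to\Br F.$$
It is functorial and compatible with the long exact sequences. We ignore universal signs.

We use the Gysin triangle (\cite{V}, \cite{D}) in the following form. Let $D\subset T$ be smooth and closed of codimension $c$. Then $H_i(T,T\setminus D)=0$ for $i<c$. If $c=1$, the group $H_1(T,T\setminus D)$ depends only on $D$, and we denote it by $A(D)$. It is generated by symbols $(\delta,u)$, with $\delta$ a closed point of $D$ and $u\in F(\delta)^\times$, and it is a quotient of $H_0(D\times\mathbb G_m)$. If $c=2$, the group $H_2(T,T\setminus D)$ receives the groups $K_2(F(\delta))$. These identifications are functorial for transversal morphisms and are compatible with purity in \'etale cohomology. For instance, $e\in H^1(D,\Q/\Z)$ pairs with $(\delta,u)$ to give $\cores(e(\delta),u)$. Removing a closed set of codimension $\ge2$ does not change $H_0$, and $H_1$ of the complement maps onto $H_1(T)$.

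Finally, let $X$ be as at the beginning of the introduction. The group $A_0(X_v)$ of classes of degree zero has finite exponent \cite{CT}, and it is zero for almost all $v$ \cite{KSz}.

\section{Algebra}

For a morphism $T'\to T$ of smooth varieties, let $B(T,T')$ be the quotient of $H^3(T,T')$ by the image of $\Pic T'\otimes\Q/\Z$. It still pairs with $H_1(T,T')$, and there is an exact sequence
$$\Br T\to\Br T'\to B(T,T')\xrightarrow{\ h\ }H^3(T).$$

We call $f:V\to U$ a \emph{good fibration} if $U$ is smooth, affine and geometrically integral of positive dimension, and $f$ is smooth and projective with geometrically integral, rationally connected fibres. The next lemma replaces Harari's specialisation theorem \cite{Ha}.

\begin{lem}\label{special}
Let $V\to U$ be a good fibration. The group $B(U,V)$ is finite. There is an irreducible finite \'etale cover $W\to U$ such that $B(U,V)\to B(P,V_P)$ is onto for every closed point $P$ with $W_P$ irreducible.
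\end{lem}

\begin{proof}
The geometric fibres are connected and simply connected. Hence $H^3(U,V)=H^0(U,R^2f_*\Q/\Z(1))$, and likewise over $P$. The stalk of this locally constant sheaf is an extension of the finite group $\Br V_{\bar\eta}$ by $\Pic V_{\bar\eta}\otimes\Q/\Z$. The monodromy on the lattice $\Pic V_{\bar\eta}$ is finite, so the same holds on the stalk. The image of $\Pic V$ has finite index in the invariants of this lattice, so $B(U,V)$ is finite. Take for $W$ the Galois cover which trivialises the sheaf.
\end{proof}

\begin{lem}\label{model}
Let $f:X\to Y$ be as in the introduction, and let $U\subset Y$ be an open set such that $V=f^{-1}(U)\to U$ is a good fibration. There are open sets $U\subset Y'\subset Y$ and $V\subset X'\subset X$, with $Y\setminus Y'$ of codimension $\ge2$, having the following properties.

{\rm(i)} The map $f$ induces a smooth morphism $X'\to Y'$. The complement $\Delta=Y'\setminus U$ is a disjoint union of smooth irreducible divisors $\Delta_i$. Its preimage in $X'$ is $Z=\coprod Z_i$, with each $Z_i$ irreducible, and $Z\to\Delta$ has a finite \'etale multisection.

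{\rm(ii)} Let $N_i$ be the kernel of $H^1(\Delta_i,\Q/\Z)\to H^1(Z_i,\Q/\Z)$. There is an exact sequence
$$\bigoplus N_i\to B(Y',X')\to B(U,V)\xrightarrow{(\rho_i)}\bigoplus H^2(\Delta_i,Z_i;\Q/\Z),$$
and $B(Y',X')$ is finite.

{\rm(iii)} Each $\Delta_i$ has a connected finite \'etale Galois cover with the following property. Call $b\in\Delta_i(K)$ \emph{general} if the fibre of this cover at $b$ is irreducible over $K$. For such $b$, the group $N_i$ maps onto the kernel of $H^1(K,\Q/\Z)\to H^1(Z_b,\Q/\Z)$, and every nonzero class $\rho_i(a)$ remains nonzero in $H^2(b,Z_b;\Q/\Z)$.
\end{lem}

\begin{proof}
By \cite{GHS}, the fibre of $f$ above each point of codimension $1$ has a component of multiplicity $1$. Keep one such component above each divisor in $Y\setminus U$, and shrink. This gives (i). The sequence in (ii) is the localisation sequence of the pair $(Y',X')$, combined with purity.

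Let $g:Z_i\to\Delta_i$ be the projection. After shrinking $\Delta_i$, the sheaves $g_*\Q/\Z$ and $R^1g_*\Q/\Z$ are locally constant and commute with base change. The cokernel $\mathcal K$ of $\Q/\Z\to g_*\Q/\Z$ has finite monodromy. One has $N_i=H^0(\Delta_i,\mathcal K)$, a finite group, and an exact sequence
$$0\to H^1(\Delta_i,\mathcal K)\to H^2(\Delta_i,Z_i;\Q/\Z)\to H^0(\Delta_i,R^1g_*\Q/\Z).$$
A class with nonzero image on the right is nonzero at every point. Choose a Galois cover which trivialises $g_*\Q/\Z$ and kills the finitely many $\rho_i(a)$ lying in the group on the left. Since inflation is injective on $H^1$, we get (iii).
\end{proof}

\section{Arithmetic}

In the first part of the next lemma, it is essential that the radius does not depend on the curve. The second part is a form of the rigidity theorem of \cite{SV}. Discs are closed, with rational centre and with radius in $|F^\times|$. Over a non-archimedean field, ``analytic'' means rigid analytic.

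\begin{lem}\label{disc}
Let $F$ be a local field and $N\ge1$.

{\rm(i)} There is $r=r(F,N)\in(0,1)$ with the following property. Let $C$ be a smooth affine $F$-curve and $\varphi:D\to C$ an analytic map from a disc of radius $R$. Then every zero-cycle of degree $0$ supported in the concentric disc of radius $rR$ has its image in $NH_0(C)$.

{\rm(ii)} If $\Gamma$ is a finite correspondence between smooth $F$-varieties, from $T_1$ to $T_2$, then the map $T_1(F)\to H_0(T_2)/N$ is locally constant.
\end{lem}

\begin{proof}
(i) We may assume that $D$ is the unit disc and that $C$ is geometrically connected. The degree zero part of $H_0(C)$ is $G(F)$, where $G$ is the generalised Jacobian. Map $C$ to $G$, sending $\varphi(0)$ to $0$, and pull back the cover $N:G\to G$ to $D$.

If $F$ is archimedean, the resulting cover is geometrically trivial. Otherwise, over the completion of $\overline F$, it is obtained by extracting $N$-th roots of units $g$ on $D$ with $g(0)=1$. One has $|g-1|\le r$ on the disc of radius $r$. The binomial series therefore splits the cover there, for an $r$ depending only on $F$ and $N$.

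In both cases the section through the origin is unique, hence defined over $F$. For a point $x$ of the small disc with residue field $F'$, this gives $[\varphi(x)]-[\varphi(0)]\in NG(F')$. It remains to take norms.

(ii) We may assume that $\Gamma$ is the identity. Choose \'etale coordinates near $x\in T_1(F)$. They have an analytic inverse on some polydisc. A point close to $x$ lies with $x$ on the preimage of a line, and this curve contains a disc of fixed radius centred at $x$. Apply (i).
\end{proof}

\begin{defi}\label{lifting}
Let $p:T'\to T$ be a morphism of smooth $k$-varieties. A \emph{lifting} $\lambda$ consists of a finite set $\Sigma$ of closed points of $T$, a zero-cycle $y$ on $\Sigma$, and for each place $v$ a class
$$c_v\in H_1(T_v,T'_v\sqcup\Sigma_v)\quad\text{with boundary}\quad(z_v,-y)\in H_0(T'_v)\oplus H_0(\Sigma_v).$$
We require each element of $H^3(T,T'\sqcup\Sigma)$ to be orthogonal to almost all $c_v$. For $\varepsilon\in B(T,T')$, we choose a lift $\tilde\varepsilon\in H^3(T,T'\sqcup\Sigma)$ and put
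$$\theta_\lambda(\varepsilon)=\sum_v\inv_v\langle\tilde\varepsilon,c_v\rangle\in\Q/\Z.$$
\end{defi}

Thus $c_v$ is an equivalence between $y$ and $p_*z_v$. The lift $\tilde\varepsilon$ exists because $H^3(\Sigma)=0$. The sum does not depend on it, by the reciprocity law for $\Br\Sigma$. We identify two liftings which agree after enlarging $\Sigma$. The following remarks will be used without further comment.

(a) Liftings can be added and pushed forward along maps of pairs, compatibly with $\theta$. If $\varepsilon$ comes from $\alpha\in\Br T'$, then $\theta_\lambda(\varepsilon)=\sum\inv_v\alpha(z_v)$.

(b) Subtracting one global class of $H_1(T,\Sigma)$ from all the $c_v$ changes $y$, but it changes neither the $z_v$ nor $\theta_\lambda$.

(c) A zero-cycle $z$ on $T'_v$, supported above the support of $y$ and with $p_*z=y$, defines a class $c_v$, which we call \emph{vertical}. Its pairing with $\tilde\varepsilon$ is $\alpha(z)$, where $\alpha$ is the restriction of $\tilde\varepsilon$ to $H^3(\Sigma,T'_\Sigma\sqcup\Sigma)=H^2(T'_\Sigma)$. Suppose that the fibres above $\Sigma$ are smooth, projective and geometrically integral. For almost all $v$, vertical classes then exist and are orthogonal to $\tilde\varepsilon$. So we may replace $c_v$ by a vertical class for all $v$ outside a large finite set, without changing $\theta_\lambda$ on a given finite subgroup.

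\medskip
Now let $f:V\to U$ be a good fibration, $A$ an affine space over $k$, and $\Gamma$ a finite correspondence from $A$ to $U$. Write $\Sigma_t$ for the reduced fibre of the support of $\Gamma$ at a point $t$. Restricting $\Gamma$ to the line through $t$ and $t'$ gives a chain $\Gamma[t,t']$ with boundary $\Gamma(t')-\Gamma(t)$. Since $H_1(A)=0$, one has $\Gamma[t,t']+\Gamma[t',t'']=\Gamma[t,t'']$ up to boundaries.

\begin{lem}\label{move}
{\rm(i)} For almost all $v$, the following holds for all $t,t'\in A(O_v)$. The fibres of $f$ above the points of $\Sigma_t$ and $\Sigma_{t'}$ have rational points. If $z,z'$ are cycles in these fibres with images $\Gamma(t),\Gamma(t')$, then the class $(\Gamma[t,t'],z'-z)\in H_1(U_v,V_v)$ is orthogonal to $B(U,V)$.

{\rm(ii)} Let $v$ be any place, $t'\in A(k_v)$, and $T\to U_v$ a smooth morphism through which $\Sigma_{t'}$ has been lifted. Fix $N\ge1$ and $\tilde a\in H^3(U_v,T)$. For $t$ close to $t'$, the lift deforms to a lift of $\Sigma_t$. The cycles $\Gamma(t)$ and $\Gamma(t')$ then agree in $H_0(T)/N$, and the class $\Gamma[t,t']\in H_1(U_v,T)$ is orthogonal to $\tilde a$.
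\end{lem}

\begin{proof}
(i) Spread out $f$, $\Gamma$ and the finitely many classes over a ring of $S$-integers. The rational points come from the Lang--Weil estimates and Hensel's lemma. Since $f$ is projective, the relative cycle extends over $O_v$. The pairing is made of pull-backs and traces along finite correspondences, so it is defined over $O_v$. Its value lies in $\Br O_v=0$.

(ii) Over the henselisation of $A_v$ at $t'$, the support of $\Gamma$ is a sum of henselian local schemes, so it lifts to $T$. Thus $\Gamma$ lifts to a correspondence from an \'etale neighbourhood $A'$ of $t'$ to $T$, and Lemma \ref{disc}(ii) applies. Since $H^3(A_v)=0$, the class $\Gamma^*\tilde a\in H^3(A_v,A')$ comes from some $\beta\in H^2(A')$. The pairing equals $\beta(t')-\beta(t)$, which is zero for $t$ close to $t'$.
\end{proof}

\begin{prop}\label{onecurve}
Suppose that $k$ has a complex place. Let $\lambda$ be a lifting for a good fibration $f:V\to U$, and let $W$ be as in Lemma \ref{special}. Let $S_0$ be a finite set of places and $n\ge1$. There exist a smooth, affine, geometrically integral curve $C$, a morphism $C\to U$ with $W\times_UC$ irreducible, and a lifting for $V_C\to C$ whose image has the same character $\theta$ as $\lambda$ and the same classes $z_v\in H_0(V_v)/n$ for $v\in S_0$.
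\end{prop}

\begin{proof}
At a complex place the pairings vanish and $H_0(V_v)/n=\Z/n$. We use vertical classes there and ignore these places from now on. Choose a finite set $S\supset S_0$, containing a finite place and the real places, outside which the $c_v$ may be taken vertical.

\smallskip
\emph{Step 1: a global family of cycles.} For $v\in S$, represent $c_v$ by $(\Gamma_v,z_v)$, with
$$\Gamma_v(0)-\Gamma_v(1)=f_*z_v-y.$$
These data are defined over a smooth finitely generated algebra $R\subset k_v$ over the algebraic closure $k_v^h$ of $k$ in $k_v$. Specialise them at a $k_v^h$-point of $R$ close to the given $k_v$-point. By Lemma \ref{disc}(ii), this does not change $z_v$ modulo $n$. It does not change $\theta_\lambda$, whose terms at $v$ are values of finitely many classes in $\Br R$. So we may assume that $\Gamma_v$ is defined over a number field $K^{(v)}\subset k_v$.

Put $A=\prod_{v\in S}R_{K^{(v)}/k}\A^1$ and $t_0=(1,\dots,1)$. Define a finite correspondence from $A$ to $U$ by
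$$\Gamma\bigl((t^{(v)})_{v\in S}\bigr)=y+\sum_{v\in S}\cores_{K^{(v)}/k}\bigl(\Gamma_v(t^{(v)})-\Gamma_v(1)\bigr).$$
For $v\in S$, let $t_v\in A(k_v)$ have coordinate $0$ in the distinguished factor $k_v$ of $K^{(v)}\otimes_kk_v$, and coordinate $1$ everywhere else. For $v\notin S$, put $t_v=t_0$. Then for every $v$
$$\Gamma(t_0)=y,\qquad\Gamma(t_v)=f_*z_v,\qquad c_v=(\Gamma[t_0,t_v],z_v).$$
Keeping $\Gamma$ fixed, add to $S$ the places excluded in Lemma \ref{move}(i).

\smallskip
\emph{Step 2: local choices.} Fix $v\in S$. Let $e_i$ be the points of $\Sigma_{t_v}\cup f(\operatorname{Supp}z_v)$, with residue fields $F_i$. Since $H^3(F_i)=0$, there is an \'etale map $U'\to U_v$, through which the $e_i$ lift with the same residue fields, and on which $h(a)$ vanishes for all $a\in B(U,V)$. We regard $z_v$ as a cycle on $V_{U'}$. Each $a$ lifts to some $\tilde a\in H^3(U_v,V_v\sqcup U')$. Restricting $\tilde a$ to $H^3(U',V_{U'}\sqcup U')$ gives a class $\alpha\in\Br V_{U'}$. Let $N$ be a multiple of $n$ which kills all these $\alpha$, for all $v\in S$. Let $m\ge1$ be such that every fibre of $f$ has a zero-cycle of degree $m$.

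Let $d=\dim U$. Choose a $k$-morphism $u:U\to\A^d$ which is \'etale at all the $e_i$, for all $v\in S$. On a small polydisc $\mathbb D_i$ over $F_i$ centred at $u(e_i)$, it has an analytic inverse $\sigma_i:\mathbb D_i\to U'$. By the implicit function theorem and Lemma \ref{disc}(ii), we can shrink $\mathbb D_i$ so that the following holds.

\smallskip
$(*)$ For each $x\in\mathbb D_i(F_i)$, the fibre above $\sigma_i(x)$ carries a zero-cycle with the same degree, and the same class in $H_0(V_{U'})/N$, as the part of $z_v$ above $e_i$.
\smallskip

On the affine line with coordinate $s$, choose generators $s_i$ of $F_i/k_v$ and discs $D_i$ over $F_i$ centred at $s_i$, so that the $D_i$ and their conjugates are pairwise disjoint. Let $D_i^0\subset D_i$ be the smaller disc given by Lemma \ref{disc}(i) for the integer $Nm$.

The degrees of the schemes $\Sigma_t$ are bounded by some integer $\nu$. Up to isomorphism there are finitely many \'etale $F_i$-algebras of degree at most $\nu$. In each of them, fix a compact set with nonempty interior, consisting of generators over $F_i$ all of whose conjugates lie in $D_i^0$.

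\smallskip
\emph{Step 3: the curve.} By strong approximation off a complex place, choose $t\in A(k)$ which is integral outside $S$ and very close to $t_v$ for $v\in S$. Write $\Sigma_t=\operatorname{Spec}L$. For $v\in S$, the points of $(\Sigma_t)_v$ gather around the $e_i$ and lift to $U'$ through the $\sigma_i$. This gives a decomposition $L\otimes k_v=\prod_iL_i$, with $L_i$ an \'etale $F_i$-algebra. By weak approximation, choose $\xi\in L$ whose components lie in the compact sets fixed above. Then $\xi$ generates $L$ over $k$. Let $\Pi(s)$ be its minimal polynomial.

Let $q_i\in F_i[s]^d$ be the Lagrange polynomial with $q_i(\xi)=u$ in $L_i^d$; if $L_i=0$, put $q_i=u(e_i)$. As $t$ tends to $t_v$, the polynomial $q_i$ tends to the constant $u(e_i)$, uniformly for $\xi$ in the compact sets. We may therefore assume that $q_i$ maps $D_i$ into a strictly smaller polydisc concentric with $\mathbb D_i$.

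Choose $p_0\in k[s]^d$ with $p_0(\xi)=u|_{\Sigma_t}$. The function $(q_i-p_0)/\Pi$ is analytic on $D_i$. By Runge's theorem, in its classical or its rigid form, and by weak approximation, there is $g\in k[s]^d$ which approximates it on $D_i$, for all $i$ and all $v\in S$. The polynomial $p=p_0+\Pi g$ then satisfies
$$p(\xi)=u|_{\Sigma_t},\qquad p(D_i)\subset\mathbb D_i.$$
Let $U_1\subset U$ be the \'etale locus of $u$, and put
$$C=\{(P,s)\in U_1\times\A^1:\ u(P)=p(s)\}.$$
This is a smooth affine curve, and $\Sigma_t$ embeds into it by $P\mapsto(P,\xi(P))$.

We are still free to add to $g$ a small polynomial $g_0+g_1s$. Let $\widetilde U$ be a geometric component of $W\times_UU_1$, or $U_1$ itself. The subvariety of $\widetilde U\times\A^1\times\A^d$ defined by $u=p(s)+\Pi(s)x$ is \'etale over the space $\A^{d+1}$ of pairs $(s,x)$. It is geometrically irreducible, as one sees over the open set $\Pi\neq0$. By Bertini's theorem \cite[6.3]{J}, the same holds for its restriction to a general line $x=g_0+g_1s$. So we may assume that $C$ is geometrically integral and that $W\times_UC$ is irreducible.

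\smallskip
\emph{Step 4: the new lifting.} Its global cycle is $\Gamma(t)$, viewed on $C$. For $v\notin S$ we take a vertical class $c'_v$, which exists by Lemma \ref{move}(i).

For $v\in S$, put $C'=C_v\times_{U_v}U'$. The formula $\varphi_i(s)=(\sigma_i(p(s)),s)$ defines an analytic map $D_i\to C'$. The cycle $\Gamma(t)$, lifted to $C'$, is the image under the $\varphi_i$ of cycles on the discs $D_i^0$. The degree of the $i$-th cycle is the multiplicity $\mu_i$ of $e_i$ in $\Gamma(t_v)=f_*z_v$. By Lemma \ref{disc}(i), there is a zero-cycle $\tau$ such that
$$\Gamma(t)=\sum_i\mu_i[\varphi_i(s_i)]+Nm\tau\quad\text{in }H_0(C').$$
Lift the first sum by means of $(*)$, and lift $m\tau$ arbitrarily. We obtain a zero-cycle $z'_v$ on $V_{C'}$ with
$$f_*z'_v=\Gamma(t)\ \text{ in }H_0(C'),\qquad z'_v=z_v\ \text{ in }H_0(V_{U'})/N.$$
The first equality gives a class $c'_v\in H_1(C',V_{C'}\sqcup(\Sigma_t)_v)$ with boundary $(z'_v,-\Gamma(t))$. We push it to $C_v$.

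It remains to compare the characters. Subtracting the global chain $\Gamma[t_0,t]$ replaces $c_v$ by $(\Gamma[t,t_v],z_v)$. Then $c_v-c'_v$ lies in $H_1(U_v,V_v)$, and it suffices to show that it is orthogonal to every $a\in B(U,V)$. For $v\notin S$, this is Lemma \ref{move}(i). For $v\in S$, compute in $H_1(U_v,V_v\sqcup U')$ with the class $\tilde a$. Lemma \ref{move}(ii), applied to $T=U'$, gives $\langle\tilde a,c_v\rangle=\alpha(z_v)$. Since $c'_v$ comes from $U'$, we have $\langle\tilde a,c'_v\rangle=\alpha(z'_v)$. These two values agree because $N\alpha=0$.
\end{proof}

In the next theorem, nothing is assumed about the arithmetic of the base. The proof is Salberger's device, applied in the affine space of divisors used by Moret-Bailly \cite{MB}. As in \cite{HW}, strong approximation takes the place of Dirichlet's theorem.

\begin{theo}\label{open}
Let $f:V\to U$ be a good fibration over a number field $k$. Assume that $V_u$ satisfies {\rm(E)} for every number field $K\supset k$ and every $u\in U(K)$. Let $\lambda$ be a lifting with $\theta_\lambda=0$. For every finite set $S_0$ of places and every $n\ge1$, there is a zero-cycle $z$ on $V$ such that $z=z_v$ in $H_0(V_v)/n$ for all $v\in S_0$.
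\end{theo}

\begin{proof}
Over a finite extension $k'$, the character of the restricted lifting is $\theta_\lambda\circ\cores=0$. A solution over $k'$ gives, by taking the norm, a solution over $k$ for $[k':k]\lambda$. Using extensions of degrees $2$ and $3$, we may thus assume that $k$ has a complex place. We again ignore the complex places. By Proposition \ref{onecurve}, we may assume that $\lambda$ comes from a lifting for $V_C\to C$, with $W\times_UC$ irreducible. Let $C^c$ be the completion of $C$ and $\partial$ its boundary.

Fix an effective zero-cycle $z_0$ on $V_C$ whose image contains the support of $y$ and at least two points of $C$. Enlarge $\Sigma$ to contain this image. Choose $S\supset S_0$ outside which the $c_v$ may be replaced by arbitrary vertical classes, and outside which the fibres above $\Sigma_v$ have rational points.

For $v\in S$, Bertini's theorem gives a smooth, geometrically integral closed curve in $(V_C)_v$ through the supports of $z_v$ and $z_0$. It is finite over $C_v$. For large $M$, by Riemann--Roch, $z_v+Mz_0$ is equivalent in $H_0$ of this curve to an effective cycle. A general such cycle has reduced image in $C_v$. Indeed, the subschemes of length $2$ which are contracted in $C_v$, or which are supported at one point, form a family of dimension at most $1$, and each of them imposes two conditions.

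Add to $\lambda$ the vertical lifting defined by $Mz_0$, whose character is zero. We may now assume that $y$ is effective of large degree and that, for $v\in S$, the cycle $z_v$ is effective with $f_*z_v$ reduced. For $v\notin S$, we take $z_v$ to be made of one rational point in each fibre above $y$, counted with the multiplicity given by $y$.

Let $A$ be the affine space of sections of $\mathcal O_{C^c}(y)$ which are equal to $1$ on $\partial$. Let $t_0=1$, and let $\Gamma(t)$ be the divisor of zeros of $t$. This defines a finite correspondence from $A$ to $C$, hence to $U$. Since $f_*z_v=y$ in $\Pic(C^c_v,\partial)$, we have $f_*z_v=\Gamma(t_v)$ for some $t_v\in A(k_v)$, with $t_v=t_0$ for $v\notin S$. Since $H_1(C_v)=0$, the class $c_v$ is determined by its boundary. It is therefore equal to $(\Gamma[t_0,t_v],z_v)$. Add to $S$ the places excluded in Lemma \ref{move}(i).

The universal divisor in $A\times C$ is an affine bundle over $C$, so its pull-back to $W\times_UC$ is irreducible. Apply Hilbert's irreducibility theorem with strong approximation off a complex place (cf. \cite{Ek}). We find $t\in A(k)$, integral outside $S$ and close to $t_v$ for $v\in S$, such that $\Gamma(t)$ is a closed point $P$ of $C$ with $W\times_UP$ irreducible.

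Now use Lemma \ref{move}(i) for $v\notin S$. For $v\in S$, use Lemma \ref{move}(ii) for the fibration $V_C\to C$, with $T=(V_C)_v$. We obtain local points $x_w$ of the $k(P)$-variety $V_P$ at all places $w$, with two properties. First, $\sum_{w|v}x_w=z_v$ in $H_0(V_v)/n$ for $v\in S$. Second, the vertical lifting which they define has character $\theta_\lambda=0$ on $B(U,V)$. Since $W\times_UP$ is irreducible, the map $B(U,V)\to B(P,V_P)$ is onto, as in Lemma \ref{special}. So $(x_w)$ is orthogonal to $\Br V_P$. By (E), there is a zero-cycle on $V_P$ which is rationally equivalent to $x_w$ for all $w$. Its image on $V$ is the required cycle.
\end{proof}

\section{The theorem}

Let $f:X\to Y$ be as in the introduction, with $d=\dim Y\ge1$. Choose $U$ so that $V\to U$ is a good fibration, and choose $X'\to Y'$ as in Lemma \ref{model}. In a lifting for $X'\to Y'$, we always take $\Sigma\subset U$. A lifting for $X'\to Y'$ or for $V\to U$ is called \emph{null} if all its $z_v$ vanish in $\CH_0(X_v)$. Since $A_0(X_v)=0$ for almost all $v$, making the $c_v$ vertical outside a large finite set does not change the classes $z_v\in\CH_0(X_v)$.

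Define
$$\Sha(Y)=\{h\in H^3(Y):\ h\text{ is orthogonal to }H_1(Y_v)=\CH^d(Y_v,1)\text{ for all }v\}.$$

Lemmas \ref{first} and \ref{third} play the part of Harari's formal lemma \cite{Ha}.

\begin{lem}\label{first}
Let $\varepsilon\in B(Y',X')$ be killed by the characters of all null liftings. Then $h(\varepsilon)$ belongs to $\Sha(Y)\subset H^3(Y')$. If $h(\varepsilon)=0$, then $\varepsilon$ comes from $\Br X$.
\end{lem}

\begin{proof}
A class in $H_1(Y'_v)$, at a single place, defines a null lifting with $\Sigma=\emptyset$. So $h(\varepsilon)$ is orthogonal to $H_1(Y'_v)$ for all $v$.

Let $D$ be the smooth part of codimension $2$ of $Y\setminus Y'$. Purity gives an exact sequence
$$0\to H^3(Y)\to H^3(Y')\to H^0(D,\Q/\Z(-1)).$$
Suppose that the residue of $h(\varepsilon)$ has order $m>1$ at a closed point of $D$. Let $F$ be a non-archimedean completion of the residue field of that point. The Galois symbol $K_2(F)\to H^2(F,\mu_m^{\otimes2})$ is onto, so the residue pairs nontrivially with an element of $K_2(F)$. The boundary of this element lies in $H_1(Y'_v)$ and is not orthogonal to $h(\varepsilon)$, a contradiction. Hence $h(\varepsilon)\in H^3(Y)$. As $H_1(Y'_v)\to H_1(Y_v)$ is onto, $h(\varepsilon)\in\Sha(Y)$.

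If $h(\varepsilon)=0$, then $\varepsilon$ comes from some $\alpha\in\Br X'$. Any element of the kernel of $H_0(X'_v)\to\CH_0(X_v)$ dies in $H_0(Y'_v)=\CH_0(Y_v)$. It thus defines a null lifting, and so it is orthogonal to $\alpha$. Suppose that $\alpha$ had a nonzero residue $\chi$ along a divisor of $X$. By the theorems of Hilbert and Chebotarev, there would be a local symbol $(\delta,u)$ on a small open set of this divisor with $(\chi(\delta),u)\ne0$. Its boundary would lie in the above kernel. Therefore $\alpha\in\Br X$, by purity.
\end{proof}

\begin{lem}\label{second}
Let $\lambda$ be a lifting for $X'\to Y'$ with $\theta_\lambda=0$. There is a lifting for $V\to U$, with the same classes $z_v\in\CH_0(X_v)$, whose character vanishes on the image of $B(Y',X')$.
\end{lem}

\begin{proof}
Let $Q_v$ be the cokernel of $A(Z_v)\to A(\Delta_v)$. The Gysin triangles give an exact sequence
$$H_1(U_v,V_v\sqcup\Sigma_v)\to H_1(Y'_v,X'_v\sqcup\Sigma_v)\to Q_v.$$
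Let $\gamma_v\in Q_v$ be the image of $c_v$. We may assume that $c_v$ is vertical for almost all $v$, and then $\gamma_v=0$ for almost all $v$. Write the other $\gamma_v$ as sums of symbols $(\delta_j,u_j)$, with $\delta_j\in\Delta(F_j)$ and $F_j$ a local field. The group $Q_v$ is killed by the degree of a multisection of $Z\to\Delta$. By Lemma \ref{disc}(ii), we may therefore move each $\delta_j$ slightly.

For each $i$, there are a number field $K_i$ and a general point $b_i\in\Delta_i(K_i)$ such that every $\delta_j$ on $\Delta_i$ is close to the image of $b_i$ under some embedding $K_i\to F_j$. This is clear if $\Delta_i$ is finite. Otherwise, work over the field of constants of $\Delta_i$. Bertini's theorem and weak approximation give a smooth, geometrically integral curve which passes near the $\delta_j$, and over which the cover of Lemma \ref{model}(iii) stays irreducible. In a complete linear system of large degree on this curve, take reduced local divisors through the nearby points. Then approximate them by Hilbert's theorem.

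Thus $(\gamma_v)$ is the image of a family of id\`eles $\sigma_i$ of the fields $K_i$, through the symbols $(b_i,\cdot)$. For $e\in N_i$, the value of $\theta_\lambda$ on the image of $e$ is $\sum_v\inv_v\langle e,\gamma_v\rangle$, and this is zero. By Lemma \ref{model}(iii), $\sigma_i$ is orthogonal to every character of $K_i$ which vanishes on $Z_{b_i}$.

By Hilbert's theorem, these are exactly the characters which vanish at all closed points $\zeta$ of $Z_{b_i}$. The norms from the fields $K_i(\zeta)$ generate an open subgroup of finite index of the id\`ele class group. Class field theory then shows that $\sigma_i$ is the product of some $u_i\in K_i^\times$ and of norms of id\`eles from these fields. Such norms die in $Q_v$. So the global element $\sum(b_i,u_i)$ of $A(\Delta)=H_1(Y',U)$ has image $\gamma_v$ for every $v$.

After enlarging $\Sigma$, this element comes from a class $c\in H_1(Y',\Sigma)$. Subtract $c$ from all the $c_v$, and make almost all of them vertical again. Each $c_v$ now comes from $H_1(U_v,V_v\sqcup\Sigma_v)$, which proves the lemma.
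\end{proof}

\begin{lem}\label{third}
Let $a\in B(U,V)$ be killed by the characters of all null liftings for $V\to U$. Then $a$ comes from $B(Y',X')$.
\end{lem}

\begin{proof}
We must show that $\rho_i(a)=0$. Choose a general point $b\in\Delta_i(K)$. After a suitable quadratic extension, we may assume that $K$ is totally imaginary. Choose a smooth affine $K$-curve in $Y'_K$ which meets $\Delta_K$ only at $b$, transversally. Let $C$ be the complement of $b$ in this curve.

We have $H^3(C)=0$. Indeed, this group is $H^2(K,H^1(\overline C))$. The module $H^1(\overline C)$ is an extension of $\Lambda\otimes\Q/\Z$, for a lattice $\Lambda$, by the torsion of an abelian variety $J$. Over a totally imaginary field, $H^3(K,\Lambda)=0$ and $H^2(K,J)=0$ \cite[Ch. I, \S4 and \S6]{Mi}.

Hence $a|_C$ comes from some $\alpha\in\Br V_C$. The residue $\chi\in H^1(Z_b,\Q/\Z)$ of $\alpha$ maps to the specialisation of $\rho_i(a)$ at $b$. By Lemma \ref{model}(iii), it suffices to show that $\chi$ comes from $H^1(K,\Q/\Z)$.

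Take closed points $\zeta_j$ of $Z_b$, and id\`eles $\sigma_j$ of the fields $K(\zeta_j)$ such that the product of their norms is an element $u\in K^\times$. Regard $C$ as a $k$-variety. Let $z_v\in H_0((V_C)_v)$ be the boundary of $\sum_j(\zeta_j,\sigma_{j,v})$, and let $y$ represent the boundary of $(b,u)$ in $H_0(C)$. Then $f_*z_v=y$ in $H_0(C_v)$, and $z_v$ vanishes in $\CH_0(X_v)$.

Every class in $\Br V_C$ vanishes on almost all $z_v$, since the $\sigma_j$ are id\`eles. As $H^3(C)=0$, these data define a lifting, whose image is a null lifting for $V\to U$. Its character takes on $a$ the value
$$\sum_v\inv_v\alpha(z_v)=\sum_j\langle\chi(\zeta_j),\sigma_j\rangle.$$
By hypothesis, this sum is always zero.

So the character defined by $\chi$ on the direct sum of the id\`ele class groups of the fields $K(\zeta)$ factors through the norm map to the id\`ele class group of $K$. The norm map of each $K(\zeta)$ is open, with image of finite index. Therefore there is $\psi\in H^1(K,\Q/\Z)$ such that $\chi-\psi$ vanishes at every closed point of $Z_b$. By Hilbert's theorem, $\chi=\psi$.
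\end{proof}

We can now prove the main result.

\begin{theo}\label{main}
Let $f:X\to Y$ be a dominant morphism of smooth, projective, geometrically integral, rationally connected varieties over a number field, with rationally connected geometric generic fibre. Assume that $Y$ and the fibres of $f$ satisfy {\rm(E)}. Then $E(X)$ is a subquotient of the dual of a finite subgroup of $\Sha(Y)$. In particular, $X$ satisfies {\rm(E)} if $\Sha(Y)=0$.
\end{theo}

\begin{proof}
Take $U$ small enough for the hypothesis on the fibres to hold above it. Let $\mathcal L$ be the group of liftings for $X'\to Y'$ whose character vanishes on $\Br X$.

The map $\mathcal L\to E(X)$ given by $\lambda\mapsto(z_v)$ is onto. Indeed, let $(z_v)$ represent an element of $E(X)$. By (E) for $Y$, there is a zero-cycle $y$ with $y=f_*z_v$ in $\CH_0(Y_v)=H_0(Y'_v)$ for all $v$. Move $y$ into $U$ and the $z_v$ into $X'$. These equalities then provide classes $c_v$, which we take to be vertical for almost all $v$.

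Let $B_0\subset B(Y',X')$ be the common kernel of the characters of the null liftings. It contains the image of $\Br X$. By Lemma \ref{first}, the finite group $B_0/\Br X$ embeds into $\Sha(Y)$. It therefore suffices to show that a lifting $\lambda\in\mathcal L$ whose character vanishes on $B_0$ has trivial image in $E(X)$.

By duality for finite groups, we can add a null lifting to $\lambda$ so that $\theta_\lambda=0$. Lemma \ref{second} replaces $\lambda$ by a lifting for $V\to U$ whose character vanishes on the image of $B(Y',X')$. By Lemma \ref{third} and duality, we can add another null lifting to make this character zero. None of these operations changes the classes $z_v\in\CH_0(X_v)$.

Let $S_0$ be a nonempty finite set of places outside which $A_0(X_v)=0$. Let $e\ge1$ kill $A_0(X_v)$ for all $v\in S_0$, and let $x$ be a closed point of $X$, of degree $m$. Theorem \ref{open}, with $n=em$, gives a global cycle $z$ such that $z-z_v=em\tau_v$ in $\CH_0(X_v)$ for $v\in S_0$. The $\tau_v$ have a common degree $\mu$, and
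$$(z-e\mu x)-z_v=e(m\tau_v-\mu x)=0.$$
In particular $z-e\mu x$ has the same degree as the $z_v$, so it also equals $z_v$ for $v\notin S_0$.
\end{proof}

\begin{cor}\label{birch}
Let $Y\subset\P^N_k$ be a smooth hypersurface of degree $\delta\ge3$, with $N\ge(\delta-1)2^\delta$. Let $X$ be smooth, projective and integral, and let $X\to Y$ be a dominant morphism whose generic fibre is birational to a homogeneous space of a connected linear group. Then $X$ satisfies {\rm(E)}.
\end{cor}

\begin{proof}
The variety $Y$ is Fano, so $Y$ and $X$ are rationally connected \cite{GHS}. By Skinner \cite{Sk}, $Y$ satisfies the Hasse principle and weak approximation over every number field containing $k$. By Liang \cite{Li1}, it therefore satisfies (E). The fibres satisfy (E) by \cite{HW2}.

It remains to show that $\Sha(Y)=0$. By the Lefschetz theorem, every element of $H^3(Y)$ is the cup product of some $\chi\in H^1(k,\Q/\Z)$ with the hyperplane class. The lines through a general point of $Y$ form a smooth complete intersection of dimension $N-1-\delta\ge1$. So the variety of pointed lines on $Y$ has a geometrically integral open subset, and $Y_v$ contains a line for almost all $v$. A line, together with $u\in k_v^\times$, defines an element of $H_1(Y_v)$ on which our class takes the value $(\chi,u)$. If the class lies in $\Sha(Y)$, then $\chi$ vanishes at almost all places, hence $\chi=0$.
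\end{proof}

\begin{rema}
Let $F(x)=0$ be an affine equation for such a hypersurface. The corollary applies to the smooth projective models of
$$F(x)=0,\qquad\operatorname{Norm}_{K/k}(\Xi)=G(x)\ne0,$$
for any finite extension $K/k$ and any polynomial $G$ not divisible by $F$. There is no bound on $[K:k]$ or on $\deg G$.
\end{rema}

\section{A variant of the statement}

We now bound $\Sha(Y)$ by Galois cohomology. We use the following case of the integral Tate conjecture for one-cycles. It is \cite[Theorem 1.3]{TX}, applied to the projection $Y_0\times\P^1\to\P^1$.

\medskip
\emph{Let $Y_0$ be a smooth, projective, separably rationally connected variety of dimension $d$ over a finite field, and let $\ell$ be a prime different from the characteristic. Then the cycle map $\CH_1(Y_0)\otimes\Z_\ell\to H^{2d-2}(Y_0,\Z_\ell(d-1))$ is onto.}
\medskip

For $d\le2$ this is classical. It follows from the Kummer sequence and the finiteness of $\Br Y_0$.

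\begin{theo}\label{variant}
Under the hypotheses of Theorem \ref{main}, put $M=H^2(\overline Y,\Q/\Z(1))$. The group $\Sha^1_\omega(k,M)$ is finite, and its order is divisible by that of $E(X)$. In particular, $X$ satisfies {\rm(E)} in each of the following cases:

{\rm(i)} the image of the Galois group in $\operatorname{Aut}M$ has cyclic Sylow subgroups;

{\rm(ii)} $\Br\overline Y=0$, and $\Pic\overline Y$ is a direct summand of a permutation module.
\end{theo}

\begin{proof}
Let $h\in\Sha(Y)$ be $\ell$-primary. For almost all $v$, the variety $Y$ has a smooth, separably rationally connected reduction $Y_0$ at $v$, and $h$ extends to the model over $O_v$. By proper base change, the extension is determined by its restriction $h_0\in H^3(Y_0,\Q_\ell/\Z_\ell(1))$.

A one-cycle on $Y_v$, together with a uniformiser, defines an element of $H_1(Y_v)$. Its pairing with $h$ is the value of the perfect pairing
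$$H^3(Y_0,\Q_\ell/\Z_\ell(1))\times H^{2d-2}(Y_0,\Z_\ell(d-1))\to\Q_\ell/\Z_\ell$$
on $h_0$ and the class of the specialised cycle. Lemma \ref{comb} below and the statement quoted above give $h_0=0$. Thus $h$ vanishes on $Y_v$ for almost all $v$, and in particular on $\overline Y$.

Since $H^1(\overline Y)=0$ and $H^3(k)=0$, the Hochschild--Serre spectral sequence embeds the kernel of $H^3(Y)\to H^3(\overline Y)$ into $H^1(k,M)$. We obtain an embedding of $\Sha(Y)$ into $\Sha^1_\omega(k,M)$.

As in Lemma \ref{special}, the Galois group acts on $M$ through a finite group $G$. By Chebotarev's theorem, $\Sha^1_\omega(k,M)$ consists of the classes in the finite group $H^1(G,M)$ which vanish on all cyclic subgroups. It is zero in case (i). In case (ii), one has $M=\Pic\overline Y\otimes\Q/\Z$, and it is zero by Shapiro's lemma. Theorem \ref{main} now gives the result.
\end{proof}

Case (ii) includes all smooth Fano complete intersections of dimension at least $3$. Case (i) holds for any $Y$ once $k$ contains the splitting field of $M$.

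\section{Appendix: Lifting one-cycles from a rationally connected special fibre}

The following lemma is an application of the comb construction of Koll\'ar, Miyaoka and Mori, in the form used in \cite[\S2]{GHS}.

\begin{lem}\label{comb}
Let $\mathcal Y$ be smooth and projective over $O_v$, with generic fibre $Y_v$ and separably rationally connected special fibre $Y_0$. Then the specialisation map $\CH_1(Y_v)\to\CH_1(Y_0)$ is onto.
\end{lem}

\begin{proof}
Let $C$ be the normalisation of an integral curve in $Y_0$. Replacing $\mathcal Y$ by its product with a projective space, we may assume that $C$ is embedded and that $\dim Y_0\ge3$.

Attach to $C$, at a closed point $p$, an immersed very free rational curve which is defined over the residue field of $p$ and is transversal to $C$. On $C$, this enlarges the normal sheaf by allowing a simple pole at $p$ in the direction of the new curve. If $H^1$ of the normal sheaf is not yet zero, its dimension drops when the point and the direction are general.

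The suitable pairs, consisting of a point and a rational curve, contain a nonempty variety which is smooth over $C$. By the theorems of Chebotarev and Lang--Weil, this variety has closed points with the same residue field as their images in $C$. So the attachment can be made over the finite field.

After finitely many steps we obtain an immersed nodal comb whose normal sheaf has no $H^1$ on $C$. On each tooth, the normal sheaf twisted down by the node has no $H^1$ either, since the tooth is free. Hence the normal sheaf of the comb has no $H^1$, and the comb lifts to $O_v$. Each tooth, being free, lifts over the corresponding unramified extension of $O_v$. The class of $C$ is that of the comb minus those of the teeth.
\end{proof}

\end{document}
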